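\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\KK}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ot}{\otimes}
\newcommand{\du}{^{\vee}}
\newcommand{\bidu}{^{\vee\vee}}

\title{Hopf algebras of dimensions $p^2q$ and $p^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

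\begin{abstract}
Let $p$ and $q$ be primes, possibly equal. We show that a non-semisimple Hopf algebra of dimension $p^2q$ over an algebraically closed field of characteristic zero is pointed or has a pointed dual. This determines all the non-semisimple Hopf algebras of dimensions $p^2q$ and $p^3$. We also show that the square of the antipode of every odd-dimensional Hopf algebra over such a field has odd order.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\KK$ be an algebraically closed field of characteristic zero. The Hopf algebras over $\KK$ whose dimension is a product of at most two primes are now known. Those of prime dimension are group algebras \cite{Zhu94}, and the non-semisimple ones of dimension $p^2$ are Taft algebras \cite{Ng02}. Zhen, Liu and Yu \cite{ZLY} have recently proved that those of dimension $pq$, with $p\neq q$, are semisimple.

The next dimensions in which non-semisimple examples are known are $p^2q$ and $p^3$. For $p\ne q$, the semisimple Hopf algebras of dimension $p^2q$ are treated in \cite{Nat99, ENO11}, and the pointed ones in \cite{AN01}. Hilgemann and Ng \cite{HN09} proved that if $H$ is non-semisimple of dimension $2p^2$, with $p$ odd, then $H$ or $H^*$ is pointed. Cheng and Ng \cite{CN11} showed that a non-semisimple Hopf algebra of dimension $4q$, with $q$ odd, is pointed when it has more than two group-like elements. They reached the conclusion of \cite{HN09} in dimension $4q$ for $q\le 11$, and proposed that it holds for every pair of distinct primes.

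In dimension $p^3$, the semisimple Hopf algebras were found by Masuoka \cite{Mas95b}, and the pointed ones in \cite{AS98, CD98, SvO98}. Garc\'ia \cite{Gar05} conjectured that these and their duals are the only ones. This was known in dimension $8$ \cite{Ste99} and in dimension $27$ \cite{BG13}.

Our main theorem settles both problems.

\begin{mainthm}\label{t:main}
Let $p$ and $q$ be primes, not necessarily distinct. If $H$ is a non-semisimple Hopf algebra of dimension $p^2q$ over $\KK$, then $H$ or $H^*$ is pointed.
\end{mainthm}

For a primitive $p$-th root of unity $\omega$, let $\mathcal R(\omega)$ be the Hopf algebra generated by a group-like element $c$ and an element $x$ with
$$
c^{pq}=1,\quad x^p=1-c^p,\quad cx=\omega xc,\quad \Delta(x)=x\ot 1+c\ot x.
$$
In the lists of non-semisimple pointed Hopf algebras in \cite[Lemma A.1]{AN01}, \cite{AS98} and \cite{Ste99}, the only members with a non-pointed dual are $\mathcal R(\omega)$ and the small quantum groups $u_\omega(\mathfrak{sl}_2)$; see \cite{CN11, Gar05}. Theorem \ref{t:main} therefore gives the following classification.

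\begin{mainthm}\label{t:list}
A Hopf algebra $H$ of dimension $p^2q$ over $\KK$ satisfies exactly one of the following:
\begin{enumerate}
\item[\rm (a)] $H$ is semisimple.
\item[\rm (b)] $H$ is pointed and not semisimple.
\item[\rm (c)] $H\cong \mathcal R(\omega)^*$ for a primitive $p$-th root of unity $\omega$.
\item[\rm (d)] $p=q$ is odd, and $H\cong u_\omega(\mathfrak{sl}_2)^*$ for a primitive $p$-th root of unity $\omega$.
\end{enumerate}
For $p\ne q$, the non-semisimple ones form exactly $5(p-1)$ isomorphism classes.
\end{mainthm}

The proof needs a result on the antipode which holds in every odd dimension. By the criterion of Kauffman and Radford \cite{KR93}, it also implies that the Drinfeld double of an odd-dimensional Hopf algebra is ribbon.

\begin{mainthm}\label{t:odd}
If $H$ is a Hopf algebra of odd dimension over $\KK$ with antipode $S$, then $S^2$ has odd order.
\end{mainthm}

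Our counting method starts from that of \cite{ZLY}. There, $G=G(H^*)$ has prime index $q$ in $H^*$, Newton's identities give a congruence modulo $q$ for traces on the algebra of $G$-double cosets of characters, and this bounds the dimensions of the simple modules from below. For us the index is $pq$. We use the action of $S^2$ to remove the extra factor $p$ from the congruence. The resulting bound no longer gives a contradiction, since it is attained by $\mathcal R(\omega)$, and most of the work lies in the cases that it leaves. We do not treat products of three distinct primes.

Section 1 collects the general tools. In Section 2 we prove Theorem \ref{t:odd}, and determine the group-like elements and the antipode of a hypothetical counterexample to Theorem \ref{t:main}. Section 3 contains estimates for its simple modules. We exclude the counterexample in Section 4 for $p\neq q$, and in Section 5 for $p=q$.

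All Hopf algebras and modules below are finite-dimensional over $\KK$. Modules are left modules unless stated otherwise.

\section{Notation and Preliminaries}

Let $H$ be a Hopf algebra of dimension $n$, with counit $\epsilon$, antipode $S$ and group $G(H)$ of group-like elements. We write $\Delta(h)=h_1\ot h_2$, and $f\rightharpoonup h=h_1f(h_2)$, $h\leftharpoonup f=f(h_1)h_2$ for $f\in H^*$. By \cite{LR87, LR88}, the semisimplicity of $H$, that of $H^*$, and the conditions $\Tr(S^2)\neq0$ and $S^2=\id$ are all equivalent. By \cite{NZ89}, $H$ is free over each Hopf subalgebra $K$, as is every relative Hopf module in ${}_K\mathcal M^H$ or $\mathcal M_K^H$.

Let $\Lambda\in H$ be a non-zero left integral and $\lambda\in H^*$ a non-zero right integral. The distinguished group-like elements $\alpha\in H^*$ and $g\in H$ are given by $\Lambda h=\alpha(h)\Lambda$ and $\lambda\rightharpoonup h=\lambda(h)g$. Radford \cite{Rad76, Rad94} proved that
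\begin{align}
S^4(h)&=g(\alpha\rightharpoonup h\leftharpoonup\alpha^{-1})g^{-1},\label{eq:S4}\\
\lambda(hh')&=\lambda\bigl(S^2(h'\leftharpoonup\alpha)h\bigr).\label{eq:nak}
\end{align}
In particular, $\ord(S^4)$ divides $\lcm(\ord g,\ord\alpha)$.

We identify each element of $G(H^*)$ with the $1$-dimensional module it defines. For a module $X$, we write $\chi_X\in H^*$ for its character and $X\du$ for its left dual. For a simple module $V$, we write $P(V)$ for its projective cover and $[X:V]$ for its multiplicity in $X$. If $\sigma$ is an algebra automorphism of $H$, a \emph{$\sigma$-map} on $X$ is a linear bijection $\phi$ such that $\phi(hx)=\sigma(h)\phi(x)$. We call $X$ \emph{$S^2$-stable} if it has an $S^2$-map, that is, if $X\cong X\bidu$. We will use the following known facts; see \cite[Section 1]{Ng08}.

\begin{enumerate}
\item[(P1)] Since $H$ is a Frobenius algebra, projective modules are injective, and the injective hull of a simple module $V$ has dimension $[H:V]=\dim P(V)$. The top and the socle of $P(V)$ differ by a twist with the Nakayama automorphism in \eqref{eq:nak}. So $\dim P(V)\ge 2\dim V$ unless $V$ is projective.

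\item[(P2)] A tensor product with a projective factor is projective. For $V$ simple, $P(V)$ is a summand of $P(\KK)\ot V$, and $P(\KK)$ is a summand of $V\du\ot P(V)$.

\item[(P3)] If $\sigma^m=\id$ and a simple module $V$ has a $\sigma$-map, then $P(V)$ has a $\sigma$-map $\phi$ with $\phi^m=\id$ \cite[Lemma A.2]{HN09}. It induces such a map on $V$.

\item[(P4)] Let $b\in G(H^*)$, and let $\phi:X\to b\ot X\bidu$ be a module map, viewed as an operator on $X$. The composite $\KK\to X\ot X\du\to b\ot X\bidu\ot X\du\to b$ is multiplication by $\Tr(\phi)$. Hence $\Tr(\phi)=0$ if $b\neq\epsilon$, or if $X$ is projective and $H$ is not semisimple.

\item[(P5)] Let $a\in G(H^*)$ have order $m$, and let $\sigma$ be $h\mapsto h\leftharpoonup a$ or $h\mapsto a\rightharpoonup h$. A $\sigma$-map $\phi$ on $X$ with $\phi^m=\id$ makes $X$ a relative Hopf module for $\KK\langle a\rangle\subseteq H^*$. So all $m$-th roots of unity have the same multiplicity as eigenvalues of $\phi$, and $m\mid\dim X$.

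\item[(P6)] A module over the skew group algebra $H\rtimes\langle S^2\rangle$ is a pair $(X,\phi)$, where $\phi$ is an $S^2$-map of order dividing $\ord(S^2)$. If the pair is simple, Clifford theory shows that $X$ is a direct sum of pairwise non-isomorphic simple $H$-modules, which $\phi$ permutes cyclically.
\end{enumerate}

We also need the following fact \cite[Corollary 3.4]{LL00}. If $p,q$ are primes, a vanishing sum of roots of unity of orders dividing a power of $pq$ splits into subsums, each running over a coset of the group of $p$-th roots or of $q$-th roots of unity. The case $p=q$, together with (P3), (P4) and their versions for right modules, gives our first lemma.

\begin{lemma}\label{l:div}
Suppose that $H$ is not semisimple and that $\ord(S^2)$ is a power of a prime $p$. Then $p\mid\dim P(V)$ for every $S^2$-stable simple module $V$. Moreover, $p$ divides $\dim Hu$ and $\dim uH$ for every idempotent $u$ fixed by $S^2$. \qed
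\end{lemma}

Define $e\in H$ by requiring that $nf(e)$ be the trace of left multiplication by $f$ on $H^*$. Thus $ne$ is the regular character of $H^*$. Hence $S^2(e)=e$, and $ec=ce=\epsilon(c)e$ for every character $c\in H$ of an $H^*$-module. In particular, $e$ is idempotent, and
\begin{equation}\label{eq:int}
\chi_X(e)=\dim eX\in\ZZ\quad\text{for every $H$-module $X$.}
\end{equation}

Fix a prime $q$. Let $\OO$ be the integral closure of $\ZZ_{(q)}$ in $\KK$, and $\fq$ the radical of the ideal $q\OO$. For $m=1$, the proof of part (a) below is the argument of \cite[Section 3.2]{ZLY}.

\begin{lemma}\label{l:newton}
Let $u\in H^*$ be an idempotent with $u(1)=1$ and $\dim uH^*=mq$. Let $uH^*u$ act on $uH^*$ by left multiplication.
\begin{enumerate}
\item[\rm (a)] Let $f\in uH^*u$. Suppose that $m$ divides the dimension of each generalized eigenspace of $f$, and that $\frac{n}{mq}f^k(e)\in\OO$ for all $k\ge1$. Then every eigenvalue of $f$ lies in $\OO$ and is congruent to $f(1)$ modulo $\fq$.
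\item[\rm (b)] Suppose that $q\nmid\ord(S)$. Let $\mathcal A\subseteq uH^*u$ be an $S$-stable ring with identity $u$ which is the $\ZZ_{(q)}$-span of a $\KK$-linearly independent set, and suppose that $f(1)\in\ZZ_{(q)}$ for all $f\in\mathcal A$. If the hypotheses of {\rm (a)} hold for the $S$-fixed elements of $\mathcal A$, then its conclusion holds for all $f\in\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) List the eigenvalues of $f$ as $y_1,\dots,y_q$, each repeated $m$ times. Since $f$ annihilates $(\epsilon-u)H^*$, we have $\sum_i y_i^k=\frac nm f^k(e)\in q\OO$ for all $k\geq1$. By Newton's identities, $\prod_i(Z-y_i)$ lies in $\OO[Z]$ and is congruent to $Z^q-c$ modulo $q$, for some $c\in\OO$. Hence $y_i\in\OO$ and $(y_i-y_j)^q\in q\OO$ for all $i,j$. Evaluation at $1$ is multiplicative and non-zero on $uH^*$, so $f(1)$ is one of the $y_i$.

(b) Evaluation at $1$ makes $\mathbb F_q$ a direct factor of the semisimple quotient of $\mathcal A/q\mathcal A$. The identity of this factor is fixed by $S$, so by averaging it lifts to an $S$-fixed element $f_0\in\mathcal A$. By (a), the eigenvalues of $f_0$ on $\KK\mathcal A$ are congruent to $1$, so $f_0$ is invertible modulo $q$. Thus there is no other factor, and $f-f(1)u$ is nilpotent modulo $q\mathcal A$ for every $f\in\mathcal A$.
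\end{proof}

The last two lemmas of this section concern Hopf algebra quotients.

\begin{lemma}\label{l:taft}
Let $\pi:H\to T$ be a Hopf algebra surjection onto a Taft algebra. If $\pi(\Lambda)\ne0$, then $\pi(g)\ne1$ and $\alpha(g)\ne1$.
\end{lemma}

\begin{proof}
The distinguished group-like elements of $T$ satisfy $\alpha_T(g_T)\neq1$, and $T$ has no non-trivial central group-like element. Since $\pi(\Lambda)$ is a non-zero left integral, $\alpha=\alpha_T\circ\pi$. Comparing \eqref{eq:S4} for $H$ and for $T$, we see that $g_T^{-1}\pi(g)$ is central. Hence $\pi(g)=g_T$.
\end{proof}

The separability idempotent in the next proof is the standard one for a coideal subalgebra with a normalized integral (cf.\ \cite{CKS20}).

\begin{lemma}\label{l:sep}
Let $\pi:H\to T$ be a Hopf algebra surjection, and put
$$
B=\{h\in H\mid h_1\ot\pi(h_2)=h\ot1\}.
$$
Suppose that $\ker\pi=H(1-y)$, where $y\in B$ is a central idempotent of $H$. Then every non-zero central idempotent $z$ of $B$ satisfies $S^2(z)=z$ and $\Tr(S^2|_{zB})\neq0$.
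\end{lemma}

\begin{proof}
The subalgebra $B$ satisfies $S^2(B)=B$ and $\Delta(B)\subseteq H\ot B$. For $b\in B$ we have $\pi(b)=\epsilon(b)1$, so $by=yb=\epsilon(b)y$. Also $S(y)=y$, because $S$ preserves $\ker\pi$. Therefore $S(y_1)\ot y_2=y_2\ot S^{-1}(y_1)$, and this element lies in $B\ot B$. For $b\in B$,
\begin{align*}
y_1\ot y_2b&=\Delta(yb_2)(S^{-1}(b_1)\ot1)=y_1S^{-1}(b)\ot y_2,\\
y_1\ot by_2&=(S(b_1)\ot1)\Delta(b_2y)=S(b)y_1\ot y_2.
\end{align*}
Applying $S\ot\id$ gives
\begin{equation}\label{eq:sep}
S(y_1)\ot y_2b=bS(y_1)\ot y_2,\qquad S(y_1)\ot by_2=S(y_1)S^2(b)\ot y_2.
\end{equation}
Since $S(y_1)y_2=1$, the first identity shows that $B$ is semisimple. Multiplying out the second shows that $S^2$ fixes the center of $B$.

Consider a simple factor $M_d(\KK)$ of $B$, with matrix units $e_{ij}$. By the first identity, the corresponding component of $S(y_1)\ot y_2$ is $\sum_{i,j}e_{ij}x\ot e_{ji}$ for a matrix $x$, and $\Tr(x)=1$. The second identity says that $bx=xS^2(b)$ for all $b\in M_d(\KK)$. So $x$ is invertible, and it is a scalar multiple of a matrix $x_0$ of finite order. The trace of $S^2$ on this factor is $\Tr(x_0)\Tr(x_0^{-1})$. Under a fixed embedding of $\overline{\QQ}$ in $\mathbb C$, this is $|\Tr(x_0)|^2>0$. Now sum over the simple factors of $zB$.
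\end{proof}

\section{The order of the antipode}

We first prove Theorem \ref{t:odd}. The proof uses the rotation operator which defines the higher Frobenius--Schur indicators \cite{KSZ06, NS07}, and it extends the parity argument of \cite{Ng04} to all powers of $2$. Rotations of large tensor powers are used for a different purpose in \cite{GLL}.

\begin{proof}[Proof of Theorem \ref{t:odd}]
Suppose that $n$ is odd and $N=\ord(S^2)$ is even. Then $\sigma=S^N$ has order $2$, its trace $t$ is an odd integer, and $\sigma(\Lambda)=\eta\Lambda$ with $\eta=\pm1$.

Let $k=2^j$ with $j\geq 1$, and let $W$ be the space of invariants in the $k$-th tensor power of the regular module. The map $x\mapsto\Lambda_1\ot\Lambda_2x$ is a bijection $H^{\ot(k-1)}\to W$, and it carries $\eta\,\sigma^{\ot(k-1)}$ to $\sigma^{\ot k}$. So the $(-1)$-eigenspace $W_-$ of $\sigma^{\ot k}$ on $W$ satisfies
\begin{equation}\label{eq:W-}
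2\dim W_-=n^{k-1}-\eta\,t^{k-1}.
\end{equation}

An element $\sum v\ot x$ of a tensor product of two modules is invariant if and only if $\sum v\ot hx=\sum S(h)v\ot x$ for all $h\in H$. If $\sum v\ot x\in H\ot H^{\ot(k-1)}$ is invariant, then
$$
\sum x\ot hS^{-2}(v)=\sum x\ot S^{-2}(S^2(h)v)=\sum S(h)x\ot S^{-2}(v).
$$
Hence the operator $C(v_1\ot\cdots\ot v_k)=v_2\ot\cdots\ot v_k\ot S^{-2}(v_1)$ preserves $W$. Since $C^{kN/2}=\sigma^{\ot k}$, it preserves $W_-$, and its eigenvalues there are roots of unity of order divisible by $2k$.

The Hopf algebra $H$ is defined over a finitely generated subfield $F$ of $\KK$, and so are $W_-$ and $C$ for every $k$. The algebraic closure $K$ of $\QQ$ in $F$ is a number field, and the characteristic polynomial of $C|_{W_-}$ has coefficients in $K$. The degree of each of its irreducible factors over $K$ is divisible by $[K(\zeta):K]$, where $\zeta$ is a primitive $2k$-th root of unity. This number is a power of $2$, and it is at least $k/[K:\QQ]$. Thus $\dim W_-$ tends to $0$ in the $2$-adic topology as $j\to\infty$. Since $n^k$ and $t^k$ tend to $1$, equation \eqref{eq:W-} gives $t=\eta n$. Hence $\sigma=\pm\id$. As $\sigma(1)=1$, we get $\sigma=\id$, a contradiction.
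\end{proof}

{\bf From now on, $H$ denotes a non-semisimple Hopf algebra of dimension $n=p^2q$ such that neither $H$ nor $H^*$ is pointed.} By \cite[Theorem 1]{HN09} and \cite{Ste99}, there is no such Hopf algebra for $q=2$. So $q$ is odd. By \eqref{eq:S4} and Theorem \ref{t:odd}, $\ord(S^2)$ divides a power of $pq$. The description of vanishing sums in Section 1 then gives:
\begin{enumerate}
\item[(P7)] If $S^2$ has trace zero and the eigenvalue $1$ on a $p$-dimensional invariant subspace of $H$, its eigenvalues there are the $p$ distinct $p$-th roots of unity.
\end{enumerate}

\begin{lemma}\label{l:pq}
Neither $|G(H)|$ nor $|G(H^*)|$ is divisible by $pq$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $|G(H)|=pq$. Let $u$ be the average of the elements of $G(H)$. Then $\dim Hu=p$. By (P4) and (P7), the $S^2$-fixed elements of $Hu$ are the multiples of $u$. Since $e=eu$ is such an element, $e=u$. Every irreducible character of $H^*$ occurs in $e$ with a non-zero coefficient, so all of them lie in $G(H)$. Thus $H$ is pointed, a contradiction.
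\end{proof}

The alternating form in the next proof is of the kind used in \cite{Ng04, HN09, CN11}.

\begin{lemma}\label{l:4q}
If $p=2$, then $G(H)$ and $G(H^*)$ are not both trivial.
\end{lemma}

\begin{proof}
Suppose that they are. Then $S^4=\id$, $S(\Lambda)=\Lambda$ and $\lambda\circ S=\lambda$ \cite{Rad94}.

Let $u\in H$ be an idempotent fixed by $S$. By \eqref{eq:nak}, the form $(x,y)=\lambda(S(x)y)$ is non-degenerate on $Hu$. It satisfies $(y,x)=(x,S^2(y))$. So the two eigenspaces of $S^2$ on $Hu$ are orthogonal, and the form is alternating on the $(-1)$-eigenspace. The eigenspaces have equal dimensions by (P4). Therefore $4$ divides $\dim Hu=\dim uH$. The same holds in $H^*$.

By this and \eqref{eq:int}, Lemma \ref{l:newton}(b) applies to the $\ZZ_{(q)}$-span of the characters, with $u=\epsilon$ and $m=4$. Let $\rho$ be the number of simple modules. The trace of $\chi_X$ on this ring is $t(X)=\sum_U[X\ot U:U]$, where $U$ runs over the simple modules, and so $t(X)\equiv\rho\dim X\pmod q$. For a simple module $V\ne\KK$ we have $t(V)\le(\rho-1)\dim V$, whence $\rho\dim V-t(V)\ge q$. Summing over the composition factors of $H$ and using $t(H)=4q$, we obtain
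$$
\sum_{V\ne\KK}\dim P(V)\le4(\rho-1).
$$

Since $\Ext^1(\KK,\KK)=0$, the module $P(\KK)$ has a composition factor $U\neq\KK$. The image of a non-zero map $P(U)\to P(\KK)$ contains $\soc P(\KK)=\KK$, so $\dim P(U)\ge2\dim U+1\geq5$. Hence some simple $V\ne\KK$ has $\dim P(V)\le3$. This $V$ is projective of dimension $2$ or $3$, and $P(\KK)$ is a summand of $V\du\ot V$. Its complement is projective, so it is not $1$-dimensional.

We can write $P(\KK)=Hu$ with $u$ an $S$-fixed idempotent. Indeed, average a lift of the idempotent of $H/\rad H$ belonging to $\KK$, and take the spectral idempotent for the eigenvalue $1$. Thus $4\mid\dim P(\KK)$, which forces $\dim P(\KK)=4$ and $U\cong\rad P(\KK)/\soc P(\KK)$. The operator $S^2$ has trace zero on $Hu$, and it fixes $u$ and $\Lambda$. So it induces $-\id$ on $U$, and $h$ and $S^2(h)$ act alike on $U$.

The matrix coefficients of $U$ therefore generate a Hopf subalgebra of $H^*$ on which $S^2=\id$. It is semisimple, so its dimension is $2$, $4$, $q$ or $2q$. Such a Hopf algebra is the group algebra of a solvable group or the dual of one \cite{Zhu94, Mas95a}. It has a non-trivial group-like element, a contradiction.
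\end{proof}

\begin{proposition}\label{p:red}
The order of $S^2$ is a power of $p$, and it equals $p$ if $p$ is odd. At least one of $H$ and $H^*$ satisfies the condition
\begin{equation}\label{eq:star}
|G(H^*)|=p,\quad\text{and $\alpha\neq\epsilon$ if $p$ is odd.}
\end{equation}
If $g\ne1$ and $\alpha\neq\epsilon$, then both of them do.
\end{proposition}

\begin{proof}
If $p=2$, then $|G(H)|,|G(H^*)|\le2$ by the theorem of Cheng and Ng quoted in the introduction \cite[Theorem I]{CN11}. The claims follow from \eqref{eq:S4} and Lemma \ref{l:4q}. So let $p$ be odd.

Suppose that $q\ne p$ and $q\mid\ord g$. By Lemma \ref{l:pq}, $G(H)=\langle g\rangle$ has order $q$, and $|G(H^*)|\in\{1,q,p,p^2\}$. Put $u=\frac1q\sum_ig^i$, so that $\dim Hu=p^2$. If $|G(H^*)|$ is $1$ or $q$, then $S^2$ has order $q$, and Lemma \ref{l:div} gives $q\mid p^2$. The value $p^2$ is also impossible: by \cite[Proposition 1.5]{HN09}, $H$ is semisimple when $H$ and $H^*$ have semisimple Hopf subalgebras of coprime dimensions with product $n$. Hence $|G(H^*)|=p$.

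Let $\beta_1,\dots,\beta_p$ be the primitive idempotents of $\KK G(H^*)$. By \cite[Lemma 1.2]{HN09}, $Hu$ is the direct sum of the spaces $Hu\leftharpoonup\beta_j$, which are $S^2$-invariant of dimension $p$, and $S^2$ has trace zero on each. The counit is non-zero on each, as $\epsilon(hu\leftharpoonup\beta_j)=\beta_j(h)$. So $1$ is an eigenvalue of $S^2$ on each, and (P7) gives $S^{2p}=\id$ on $Hu$. By \eqref{eq:S4}, $S^{4p}$ is conjugation by $g^p$. Hence $Hu=uHu$, and applying $S$ shows that $u$ is central. The ideal $H(1-u)$ is generated by $g-1$, so it is a Hopf ideal. The quotient has dimension $p^2$ and $\Tr(S^2)=0$ on it, so it is a Taft algebra \cite{Ng02}. In this quotient, $\Lambda=u\Lambda$ is non-zero and $g$ becomes $1$. This contradicts Lemma \ref{l:taft}.

Thus $g$, and by duality $\alpha$, has $p$-power order. By Theorem \ref{t:odd}, so does $S^2$, and $g$ and $\alpha$ are not both trivial. If $p\mid|G(H)|$, then $|G(H)|=p$. Indeed, by Lemma \ref{l:pq} the only other possibility is $|G(H)|=p^2$ with $q\neq p$, and then Lemma \ref{l:div}, applied to the average of $G(H)$, gives $p\mid q$. The same holds for $G(H^*)$, and the claims follow.
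\end{proof}

\section{Double cosets of simple modules}

{\bf We assume from now on that $H$ satisfies \eqref{eq:star}.} Write $G=G(H^*)=\langle a\rangle$, with $a=\alpha$ whenever $\alpha\ne\epsilon$, and put $P=P(\KK)$. By Lemma \ref{l:div}, $p\mid\dim P$.

The group $G\times G$ acts on the isomorphism classes of simple modules by tensoring on the two sides. We call its orbits \emph{double cosets}; one of them is $G$. Let $\rho$ be their number, and put $\theta=q/\rho$. Since $H^*$ is not pointed, $\rho\ge2$. We choose a member $V_D$ of each double coset $D$, and write $[X:D]=\sum_{V\in D}[X:V]$.

If $V$ is simple and $a\ot V\cong V$, let $L=L_V$ be a $\sigma$-map on $V$ for $\sigma(h)=h\leftharpoonup a$, with $L^p=\id$. If $V\ot a\cong V$, define $R=R_V$ in the same way for $\sigma(h)=a\rightharpoonup h$. In either case $p\mid\dim V$ by (P5). When both exist, $LR$ and $RL$ differ by a $p$-th root of unity. We divide the double cosets into four types and define numbers $v_D$, $c_D$ as follows, where $V=V_D$.
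$$
\begin{array}{c|l|c|c}
\text{type}&\text{condition}&v_D&c_D\\ \hline
\text{I}&|D|=p&\dim V&\dim P(V)/p\\
\text{II}&|D|=1,\ LR\ne RL&\dim V/p&\dim P(V)/p\\
\text{III}&|D|=p^2&p\dim V&\dim P(V)/p\\
\text{IV}&|D|=1,\ LR=RL&\dim V&\dim P(V)/p^2
\end{array}
$$
Put $w_D=c_Dv_D=|D|\dim V\dim P(V)/p^2$. Decomposing the regular module gives $\sum_Dw_D=q=\rho\theta$. Since $w_G>0$, it follows that
\begin{equation}\label{eq:pigeon}
\text{if $w_D\ge\theta$ for all $D\ne G$, then $w_D<2\theta$ for all $D\ne G$.}
\end{equation}

\begin{lemma}\label{l:types}
Let $V$ belong to the double coset $D$.
\begin{enumerate}
\item[\rm (a)] If $D$ has type {\rm II} and $U$ is simple with $a\ot U\cong U$, then $V\ot U\cong\bigoplus_{i=0}^{p-1}a^i\ot M$ for some module $M$.
\item[\rm (b)] We have $w_D\ge\dim P/p$ for type {\rm II}, and $w_D\ge\dim P$ for types {\rm III} and {\rm IV}.
\end{enumerate}
\end{lemma}

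\begin{proof}
(a) The operator $R_V\ot L_U^{-1}$ is a module automorphism of $V\ot U$ whose $p$-th power is $\id$. The isomorphism $L_V\ot\id:V\ot U\to a\ot V\ot U$ permutes its $p$ eigenspaces cyclically. Take $M$ to be one of them.

(b) For type III this is (P2). Let $|D|=1$. Identify the projective module $V\du\ot P(V)$ with $\Hom_\KK(V,P(V))$, where $h\cdot x=h_2xS(h_1)$. Write $\bar x$ for the composite of $x$ with $P(V)\to V$. Then $\tau_j(x)=\Tr(R^j\bar x)$ is a non-zero module map to $a^j$ for each $j$. So $\bigoplus_{j=0}^{p-1}P(a^j)$ is a summand of $V\du\ot P(V)$, which proves the claim for type II.

For type IV, we may assume by (P3) that $L$ is induced by a map $\tilde L$ of the same kind on $P(V)$, with $\tilde L^p=\id$. Then $\Theta(x)=\tilde LxL^{-1}$ is a module automorphism. By (P5), its fixed space $M$ is a projective module of dimension $\dim V\dim P(V)/p$. Since $LR=RL$, we have $\tau_j\circ\Theta=\tau_j$, so each $\tau_j$ is non-zero on $M$. Hence $\dim M\ge p\dim P$.
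\end{proof}

\begin{lemma}\label{l:stable}
Let $p$ be odd, and let $V\in D$. Then $V\bidu\in D$, and $V$ is $S^2$-stable if and only if $a\ot V\cong V\ot a$. If $D$ has type {\rm I} and $p\nmid\dim V$, then $V$ is $S^2$-stable.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:S4}, since $a=\alpha$ and $S^2$ is a power of $S^4$. In the last case $a\ot V\not\cong V$, so $D=\{a^i\ot V\}$, and there is an isomorphism $\phi:V\to b\ot V\bidu$ with $b\in G$. We may scale it so that $\phi^p=\id$. Since $p\nmid\dim V$, its trace is non-zero. Hence $b=\epsilon$ by (P4).
\end{proof}

Following \cite{ZLY}, put $u=\frac1p\sum_ia^i\in H^*$ and
$$
\chi_D=u\chi_{V_D}u=\frac1{|D|}\sum_{V\in D}\chi_V.
$$
The $\chi_D$ form a basis of a $\QQ$-algebra $A$ with identity $u$, and $u\chi_Xu=\sum_D[X:D]\chi_D$. The trace of left multiplication by $u\chi_Xu$ on $A$ is
$$
t(X)=\sum_D\frac1p\sum_{b\in G}[X\ot b\ot V_D:D].
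$$
Each term of the outer sum lies between $0$ and $\dim X$. The term $D=G$ vanishes when $X$ is simple and not in $G$. So the additive function
$$
\kappa(X)=\bigl(\rho\dim X-t(X)\bigr)/q
$$
is zero on $G$ and positive on the other simple modules, and
\begin{equation}\label{eq:kappa}
\dim X\ge\theta\,\kappa(X).
\end{equation}

\begin{lemma}\label{l:cong}
{\rm (a)} If $f\in A$ and $pf^k(e)\in\ZZ$ for all $k\ge1$, then every eigenvalue of $f$ on $A$ is congruent to $f(1)$ modulo $\fq$. This applies to $\chi_D$ when $D$ has type {\rm I}, {\rm II} or {\rm IV}, and to $p\chi_D$ when $D$ has type {\rm III}.

{\rm (b)} Let $V\in D\ne G$, and assume that $q\ne p$ if $D$ has type {\rm II}. Then $\kappa(V)$ is a positive integer multiple of $1$, $p$, $1/p$, $1$ for the types {\rm I}, {\rm II}, {\rm III}, {\rm IV} respectively. In particular, $v_D\ge\theta$.
\end{lemma}

\begin{proof}
(a) We have $\dim uH^*=pq$. By Lemma \ref{l:div} for $H^*$, the generalized eigenspaces of an $S^2$-fixed element of $uH^*u$ have dimensions divisible by $p$. If $p$ is odd, $S^2$ fixes $A$ pointwise by Lemma \ref{l:stable}, and Lemma \ref{l:newton}(a) applies with $m=p$. If $p=2$, then Lemma \ref{l:newton}(b) applies to the $\ZZ_{(q)}$-span of the $\chi_D$, by \eqref{eq:int}.

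Put $X=\bigoplus_i a^i\ot V_D$ for type III, and $X=V_D$ otherwise. Then $f=u\chi_Xu$ equals $u\chi_X$ or $\chi_Xu$. So $pf^k$ equals $pu\chi_X^k$ or $p\chi_X^ku$, and it is a character. Now use \eqref{eq:int}.

(b) The element $f$ above is integral over $\ZZ$, because all the $pf^k$ are characters. So $t(X)$ is an integer, and (a) gives $\kappa(X)\in\ZZ$. This settles the types I, III and IV.

For type II we have $t(V)=\sum_{D'}[V\ot V_{D'}:D']$. If $a\ot V_{D'}\cong V_{D'}$, the term for $D'$ is divisible by $p$ by Lemma \ref{l:types}(a). Otherwise $G$ acts freely on $D'$ from the left, and the term is divisible by $p$ because $a\ot V\cong V$. As $p\mid\dim V$ and $q\neq p$, we get $p\mid\kappa(V)$. The last claim follows from \eqref{eq:kappa}.
\end{proof}

The largest pointed subcoalgebra of $H^*$ is a Hopf subalgebra. Let $\pi:H\to T$ be the corresponding Hopf algebra quotient. The $T$-modules are the $H$-modules whose composition factors all lie in $G$.

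\begin{lemma}\label{l:block}
Suppose that all composition factors of $P$ lie in $G$. Then there are central idempotents $E_D\in H$ with sum $1$ such that the $HE_D$-modules are the modules whose composition factors all lie in $D$. Moreover, $\ker\pi=H(1-E_G)$, the quotient $T$ is a Taft algebra of dimension $p^2$, $\pi(g)\neq1$ and $\alpha(g)\ne1$.
\end{lemma}

\begin{proof}
By (P2), the composition factors of $P(V)$ lie in the double coset of $V$. This gives the $E_D$ and the description of $\ker\pi$. Hence $T$ is not semisimple, and $\dim T=p\dim P$ is divisible by $p^2$. Since $H^*$ is not pointed, $\dim T=p^2$, so $T$ is a Taft algebra \cite{Ng02}. As $E_G\Lambda=\Lambda$, Lemma \ref{l:taft} applies.
\end{proof}

\section{Non-semisimple Hopf algebras of dimension $p^2q$}

{\bf In this section $q\neq p$.} By Lemma \ref{l:cong}, $v_D\ge\theta$ for every $D\ne G$. Our first goal is to verify the hypothesis of Lemma \ref{l:block}. For odd $p$ this requires a second congruence, for characters twisted by $S^2$.

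\begin{lemma}\label{l:thin}
Let $p$ be odd, and suppose that $\dim P\ge\theta$. Then $\theta\le w_D<2\theta$ for all $D\neq G$. Moreover, if $D\ne G$ has type {\rm I} or {\rm II}, its members are projective.
\end{lemma}

\begin{proof}
Let $D\ne G$. For types III and IV, $w_D\ge\dim P\ge\theta$. For types I and II, Lemmas \ref{l:stable} and \ref{l:div} show that $p$ divides $\dim V_D$ or $\dim P(V_D)$, so $c_D\ge1$ and $w_D\geq\theta$. The first claim now follows from \eqref{eq:pigeon}. For types I and II it gives $\dim P(V_D)<2p$. Hence $\dim P(V_D)=p$ by (P1), and $w_D=v_D$ is an integer.

Suppose that $V\notin G$ is a non-projective simple module of type I or II. Then $2\le\dim V<p/2$, so $V$ has type I and is $S^2$-stable. Every $w_D$ is at least $1$, and one of them equals $\dim V$, so $\theta>1$. Thus $w_D\ge2$ for all $D\ne G$, and
\begin{equation}\label{eq:rho}
q-\rho\ge\rho-1\geq 1.
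\end{equation}

Let $\omega$ be a primitive $p$-th root of unity. Choose an $S^2$-map $\phi$ on $P(V)$ with $\phi^p=\id$. Its trace is zero, so its $p$ eigenvalues are distinct. The induced map on $V$ therefore has eigenvalues $\omega^i$, $i\in I$, for a subset $I\subset\ZZ/p\ZZ$ with $|I|=\dim V$. In particular, its trace on $V$ is not zero.

For a pair $(X,\phi)$ as in (P6), define $\tilde\chi_X\in H^*$ by $\tilde\chi_X(h)=\Tr(h\phi|_X)$. These twisted characters are additive on exact sequences, multiplicative on tensor products, and fixed by $S^2$. Since $\phi$ commutes with $e$, we have $\tilde\chi_X(e)\in\ZZ[\omega]$. Equip the members of $G$ with $\phi=\id$. By Lemma \ref{l:stable}, $a\tilde\chi_V$ and $\tilde\chi_Va$ are proportional. They take the same non-zero value at $1$, so they are equal. Hence $f=u\tilde\chi_V$ lies in $uH^*u$, and it satisfies the hypotheses of Lemma \ref{l:newton}(a) with $m=p$.

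A simple pair $(U,\phi)$ has $\tilde\chi_U=0$ unless $U$ is a simple $H$-module. In that case, up to a power of $\omega$, the element $u\tilde\chi_Uu$ depends only on the double coset of $U$, and it is a combination of matrix coefficients of the members of that double coset. Choose one such element for each double coset where it exists and is non-zero. We obtain $\tilde\rho\le\rho$ linearly independent elements, one of which is $u$. Their span is stable under $f$, since $f\cdot u\tilde\chi_Uu=u\tilde\chi_{V\ot U}u$. Each diagonal entry of $f$ in this basis is a sum of at most $|I|$ powers of $\omega$, and the entry at $u$ is zero. So the trace is $\sum_im_i\omega^i$, with integers $m_i\ge0$ such that
\begin{equation}\label{eq:mi}
\sum_{i\in\ZZ/p\ZZ}m_i\le(\tilde\rho-1)|I|.
\end{equation}

Since $q$ is unramified in $\ZZ[\omega]$, Lemma \ref{l:newton}(a) gives
$$
\sum_im_i\omega^i\equiv\tilde\rho\sum_{i\in I}\omega^i\pmod{q\ZZ[\omega]}.
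$$
Thus $m_j\equiv m_i-\tilde\rho\pmod q$ whenever $i\in I$ and $j\notin I$. By \eqref{eq:mi}, some $i\in I$ has $m_i<\tilde\rho$. So \eqref{eq:rho} gives $m_j\ge q-\tilde\rho\ge\rho-1$ for every $j\notin I$. There are more than $|I|$ such indices $j$, which contradicts \eqref{eq:mi}.
\end{proof}

\begin{proposition}\label{p:P}
All composition factors of $P$ lie in $G$.
\end{proposition}

\begin{proof}
Suppose not. Note that no composition factor of $P$ is projective.

First let $p=2$, and let $D\ne G$. For types I, II and III we clearly have $c_D\ge1$. For type IV, $\dim V_D$ is even and $\dim V_D\dim P(V_D)\ge4\dim P\geq 8$, so again $c_D\ge1$. By \eqref{eq:pigeon}, $c_D<2$ for all $D\ne G$. Now let $V\in D\neq G$ be a composition factor of $P$. Since $\dim P(V)\ge2\dim V\ge4$, it must have type IV, with $\dim V=2$ and $\dim P(V)<8$. Then $w_D<4\leq\dim P$, contrary to Lemma \ref{l:types}(b).

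Now let $p$ be odd. Since $P\bidu\cong P$, the composition factors of $P$ outside $G$ form orbits under $V\mapsto V\bidu$. Let $\nu\ge1$ be the number of these orbits, counted with multiplicity. An orbit of type III has length $p$ by Lemma \ref{l:stable}. So Lemma \ref{l:cong}(b) gives $\kappa(P)\ge\nu$, and $\dim P\ge\nu\theta$ by \eqref{eq:kappa}. By Lemma \ref{l:thin}, each of these factors lies in a double coset $D$ of type III or IV, and $\dim P\le w_D<2\theta$. Hence $\nu=1$. Let $Y$ be the direct sum of the members of the unique orbit. For both types, $p\mid\dim Y$.

Some simple module outside $G$ embeds in $P/\soc P$. Otherwise, tensoring with $G$ would give $\Ext^1(V,b)=0$ for all simple $V\notin G$ and all $b\in G$. Then a simple submodule of the quotient of $P$ by its largest $T$-submodule would lift to $P$, although $\soc P\in G$.

Since $P$ is $S^2$-stable, it follows that there is a submodule $N\supset\soc P$ with $N/\soc P\cong Y$. The quotient $P/N$ is a $T$-module. It is the largest such quotient of $P$, because $N$ has simple socle and therefore no non-zero $T$-module quotient. Hence $P/N$ is the projective cover of $\KK$ over $T$. Its dimension is $1$ if $T$ is semisimple, and it is divisible by $p$ otherwise, by Lemma \ref{l:div}. But
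$$
\dim P/N=\dim P-\dim Y-1\equiv-1\pmod p,
$$
which is impossible for odd $p$.
\end{proof}

We can now apply this proposition to both $H$ and $H^*$.

\begin{proof}[Proof of Theorem \ref{t:main} for $q\ne p$]
By Proposition \ref{p:P} and Lemma \ref{l:block}, $T$ is a Taft algebra and $\alpha(g)\ne1$. By Proposition \ref{p:red}, $H^*$ also satisfies \eqref{eq:star}, so it too has a Taft quotient. Thus $H$ has a non-semisimple Hopf subalgebra $T'$ of dimension $p^2$. The $T$-module $P$ is projective over $T'$ and maps onto $\KK$, so it is not semisimple over $T'$. Hence the Hopf subalgebra $\pi(T')$ of $T$ is not semisimple, and $\pi$ maps $T'$ isomorphically onto $T$.

Define $B$ as in Lemma \ref{l:sep}. By \cite{Rad85}, multiplication $B\ot T'\to H$ is bijective. So $B$ maps bijectively onto the $H$-module $M=H/H(T')^+$, where $(T')^+=T'\cap\ker\epsilon$. The operator $S^2$ induces an $S^2$-map $\phi$ on $M$.

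Tensoring on the right with a $T$-module preserves the class of $HE_D$-modules for each $D$. Hence $(\id\ot\pi)\Delta(E_D)=E_D\ot1$, that is, $E_D\in B$. Lemma \ref{l:sep}, with $y=E_G$, now gives
$$
\Tr(\phi|_{E_DM})=\Tr(S^2|_{E_DB})\ne0.
$$
Fix $D\neq G$. By (P6), some $V\in D$ has an $S^2$-map $\phi_V$ with non-zero trace.

The type of $D$ is not IV. For if it were, $L\phi_VL^{-1}$ would be a multiple of $\phi_V$ with the same trace, so $L$ would commute with $\phi_V$. By \eqref{eq:S4}, $\phi_V^2$ is a multiple of $gRL^{-1}$, so $L$ would commute with the action of $g$. But $Lg=\alpha(g)gL$ and $\alpha(g)\neq1$.

By (P4), $V$ is not projective. All composition factors of $P(V)$ lie in $D$, so $\dim P(V)$ is a proper multiple of $\dim V>1$, and it is not prime. It is divisible by $p$ by Lemma \ref{l:div}. Hence $\dim P(V)\ge2p$ and $c_D\ge2$. Thus $w_D\ge2\theta$ for every $D\ne G$, which contradicts \eqref{eq:pigeon}.
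\end{proof}

\section{Non-semisimple Hopf algebras of dimension $p^3$}

{\bf In this section $q=p$,} so $p$ is odd. The arguments of Section 4 do not apply, as $p$ ramifies in $\ZZ[\omega]$. On the other hand, $\sum_Dw_D=p\leq\dim P$, so Lemma \ref{l:types}(b) excludes the types III and IV. A simple module $V$ of type I has $(\dim V)^2\le pw_D<p^2$. By Lemma \ref{l:stable}, every simple module is therefore $S^2$-stable and satisfies $a\ot V\cong V\ot a$. In particular, all the $c_D$ are positive integers.

\begin{lemma}\label{l:noI}
Every double coset other than $G$ has type {\rm II}.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of double cosets of type I other than $G$, and suppose that $r=|\mathcal D|\ge1$. Let $v$ be the least of the $v_D$ with $D\in\mathcal D$, and let $s$ be the sum of the $w_D$ of type II. Put $\ell(X)=\sum_{D\in\mathcal D}[X:D]$. We proceed in four steps.

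\smallskip
(i) \emph{We have $(r+1)v>p$ and $v>c_G$, and $c_D=1$ for $D\in\mathcal D$.}
Let $V\in D\in\mathcal D$ have dimension $v$. The matrix of $\chi_D$ on $A$ has the integer entries $[V\ot V_{D'}:D'']$. By Lemma \ref{l:cong}(a), its only eigenvalue modulo $p$ is $v$. If $D'$ has type II and $D''$ has type I, the entry is divisible by $p$, since $V_{D'}\ot a\cong V_{D'}$ and $G$ acts freely on $D''$ from the right. So the matrix is block triangular modulo $p$, and the trace of the block indexed by $\mathcal D\cup\{G\}$ is congruent to $(r+1)v$. This trace lies between $0$ and $rv$. Hence $(r+1)v\ge p$, and the inequality is strict because $p$ is prime. The other claims follow from $p=c_G+s+\sum_{D\in\mathcal D}c_Dv_D$.

\smallskip
(ii) \emph{We have $s=0$, and $\ell(X)=r\dim X/p$ for every projective module $X$.}
By (i), $\ell(P(V_D))\le r$ for $D\in\mathcal D$, and $\ell(P)<(r+1)c_G$. If $V\in D\in\mathcal D$, the injective hull of $V$ has dimension $p$, so it has no composition factor $U$ of type II. Thus $\ell(P(U))=0$ for such $U$. Since $\ell(H)=p^2r$ by (P1), decomposing the regular module gives
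$$
pr=\ell(P)+\sum_{D\in\mathcal D}v_D\,\ell(P(V_D)).
$$
Substituting $p=c_G+s+\sum_{D\in\mathcal D}v_D$, we find
$$
rs+\sum_{D\in\mathcal D}v_D\bigl(r-\ell(P(V_D))\bigr)=\ell(P)-rc_G<c_G.
$$
Here $v_D>c_G$, and Lemma \ref{l:types}(b) shows that $s=0$ or $s\ge c_G$. So every term on the left vanishes, and (ii) follows.

\smallskip
Now $\rho=r+1$. By Lemma \ref{l:cong}(b), \eqref{eq:pigeon} and \eqref{eq:kappa}, $\kappa(V)=1$ for every simple $V\notin G$. Thus $\kappa=\ell$, and (ii) becomes
\begin{equation}\label{eq:tX}
t(X)=\dim X\quad\text{for every projective module $X$.}
\end{equation}
The element $z=\chi_H/n$ lies in $A$, and $fz=zf=f(1)z$ for all $f\in A$. So $A=\QQ z\times A'$ for a $\QQ$-algebra $A'$.

\smallskip
(iii) \emph{The algebra $A'$ is semisimple.}
For a simple $A'$-module $M$ and $D\in\mathcal D$, put
$$
\delta_M(D)=v_D\dim_\QQ M-\Tr(\chi_D|_M).
$$
This is an integer, and it is divisible by $p$ by Lemma \ref{l:cong}(a). The matrix of $\chi_D$ on $A$ is non-negative, and the dimensions form a positive left eigenvector with eigenvalue $v_D$. So its eigenvalues have absolute value at most $v_D$, and $\delta_M(D)\ge0$. The sum of the $\delta_M(D)$ over the composition factors $M$ of the regular $A'$-module is $p\,\kappa(V_D)=p$. For each $M$, some $\delta_M(D)$ is non-zero. Otherwise $\Tr(f|_M)=f(1)\dim_\QQ M$ for all $f\in A$, which fails for $f=z$. Hence each $M$ occurs just once in the regular $A'$-module. It already occurs in $A'/\rad A'$, so $\rad A'=0$.

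\smallskip
(iv) Let $D\in\mathcal D$ and $X=P(V_D)$. By \eqref{eq:tX} and (P2), $u\chi_Xuf$ has trace zero on $A'$ for all $f\in A$. By (iii), the $A'$-component of $u\chi_Xu$ vanishes, so $u\chi_Xu=pz$. Comparing the coefficients of $\chi_D$, we obtain $[X:D]=p\,[H:D]/p^3=1$. But $\dim V_D<p=\dim X$, and both the top and the socle of $X$ lie in $D$ by (P1). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} for $q=p$]
Put $b_G=u$, and $b_D=\chi_D/p$ for $D\ne G$. By Lemma \ref{l:noI}, $b_D(1)=v_D$ for all $D$. For $D,D'\ne G$, write $V_D\ot V_{D'}\cong\bigoplus_ia^i\ot M$ as in Lemma \ref{l:types}(a). Then
$$
b_Db_{D'}=\frac1p\,u\chi_Mu=\frac{[M:G]}p\,b_G+\sum_{D''\ne G}[M:D'']\,b_{D''}.
$$
The dimensions of $M$ and of all simple modules outside $G$ are divisible by $p$, so $p\mid[M:G]$. Thus the $b_D$ span a ring with non-negative integer structure constants. Since $pb_D(e)\in\ZZ$ for all $D$, Lemma \ref{l:cong}(a) applies to every element of this ring.

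For $D\ne G$, the trace of $b_D$ on $A$ is therefore an integer congruent to $\rho v_D$ modulo $p$. It lies between $0$ and $(\rho-1)v_D$, so $v_D\ge\theta$. By \eqref{eq:pigeon}, $c_D=1$. Hence every simple module outside $G$ is projective of dimension $p$, and $v_D=w_D=1$. In particular, Lemma \ref{l:block} applies. It gives $\pi(g)\ne1$ and $\dim P=p$, so that $\rho=p$.

Since $b_D(1)=1$ for all $D$, the set of the $b_D$ is closed under multiplication. It is a group of order $p$, because $\KK$ is a composition factor of $V_D\du\ot V_D$. Let $\psi$ be a non-trivial character of this group, and put $c=\sum_D\psi(b_D)E_D$. If $b_Db_{D'}=b_{D''}$, the tensor product of an $HE_D$-module and an $HE_{D'}$-module is an $HE_{D''}$-module. Hence $c$ is group-like. It has order $p$ and $\pi(c)=1$, while $\pi(g)$ has order $p$. So $p^2$ divides $|G(H)|$, contrary to Lemma \ref{l:pq}.
\end{proof}

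This proves Theorem \ref{t:main}, and with it Theorem \ref{t:list}.

\end{document}
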